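\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\A}{{\mathcal A}}
\newcommand{\B}{{\mathcal B}}
\newcommand{\Dk}{{\mathcal D}}
\newcommand{\Gk}{{\mathcal G}}
\newcommand{\Mk}{{\mathcal M}}
\newcommand{\Rk}{{\mathcal R}}
\newcommand{\w}{{\mathsf w}}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\lam}{\lambda}
\newcommand{\sig}{\sigma}
\newcommand{\wt}{\widetilde}
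\newcommand{\lmin}{\ell_{\min}}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title{Joinings of substitutions of non-constant length}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the ergodic self-joinings of a primitive substitution dynamical system whose Perron--Frobenius eigenvalue is neither a Pisot nor a Salem number. Apart from those which are relatively independent over the Kronecker factors, there are only finitely many up to shifts, and each is a finite extension generated by a substitution. The same holds for joinings of two such systems with a common Perron--Frobenius eigenvalue. Consequently, measurable isomorphisms between them are finitary, the measurable centralizer is virtually $\Z$, and every factor has either discrete spectrum or finite fibres. The proof uses the Subspace Theorem twice: for spectral measures, and for the relative position of two substitution hierarchies.
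\end{abstract}

\maketitle

\section{Introduction}\label{intro}

The question addressed here is the following: in what ways can two substitution dynamical systems be joined? It includes the measure-theoretic isomorphism problem and the description of factors and centralizers. We answer it for substitutions with a common Perron--Frobenius eigenvalue which is neither a Pisot nor a Salem number.

We begin with the definitions; a general reference is \cite{Queff}. A {\em substitution} $\zeta$ on a finite alphabet $\A$ assigns a nonempty word to each letter, and acts on words and sequences by concatenation. Its matrix records how often each letter occurs in each $\zeta(a)$. If a power of this matrix is positive, $\zeta$ is {\em primitive}, and we write $\theta_\zeta$ for the Perron--Frobenius eigenvalue. The subwords of the words $\zeta^n(a)$ define a subshift $X_\zeta\subset\A^\Z$, on which the shift $T$ is minimal and has a unique invariant probability measure $\mu$. More generally, call a subshift {\em primitive morphic} if it is defined by the subwords of $\Psi(\zeta^n(a))$, where $\zeta$ is primitive and $\Psi$ replaces letters by nonempty words. These subshifts are also minimal and uniquely ergodic.

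A {\em joining} of two measure-preserving systems $X$ and $Y$ is an invariant probability measure $\lam$ on $X\times Y$ with the given marginals. It is a {\em finite extension} of $Y$ if its conditional measures over $Y$ have finite support. We say that $\lam$ is of {\em Kronecker type} if $\int f(x)g(y)\,d\lam=0$ whenever $g\in L^2(Y)$ and $f\in L^2(X)$ is orthogonal to all eigenfunctions. This means that $\lam$ is relatively independent over the two Kronecker factors. The condition is symmetric in $X$ and $Y$, because intertwining operators respect the splitting into discrete and continuous spectrum. If $X$ is weakly mixing, only the product measure is of Kronecker type.

When all the words $\zeta(a)$ have the same length, $\zeta$ acts on pairs of letters. The ergodic classes of this bi-substitution give finitely many distinguished self-joinings. Queff\'elec \cite{Queff} computed the maximal spectral type from these classes, and Berlinkov and Solomyak \cite{BeSo} deduced a criterion for singularity by combining her theory with the self-similar cocycles that describe ergodic sums. Measurable homomorphisms and centralizers in constant length were studied by Host and Parreau \cite{HP} and by Lema\'nczyk and Mentzen \cite{LM}.

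In non-constant length there is no bi-substitution, and \cite{BeSo} closes with questions about this case. The spectral cocycle has since produced sufficient conditions for singularity; see \cite{BGM,Yaari} and the survey \cite{BSsurvey}. Topological factor maps are also well understood \cite{DDMP,DL}. To our knowledge, however, the joinings of weakly mixing substitution systems have been determined only in special families, such as Chacon's map \cite{JRS} and self-similar exchanges of three intervals \cite{FHZ}. There, nearby orbits separate by slipping one step relative to each other, a mechanism akin to Ratner's for horocycle flows \cite{Ratner}. A general substitution offers no such mechanism.

Our hypothesis on $\theta=\theta_\zeta$ is
\begin{equation}\label{H}
\theta\ \text{has a Galois conjugate}\ \theta'\ne\theta\ \text{with}\ |\theta'|>1. \tag{H}
\end{equation}
Equivalently, $\theta$ is not a Pisot number (integers included) or a Salem number. The characteristic polynomial may be reducible, and the system may have eigenvalues.

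\begin{theorem}\label{th-main}
Let $\zeta$ and $\xi$ be primitive substitutions. Suppose that $\theta_\zeta$ satisfies \eqref{H} and that $\log\theta_\xi/\log\theta_\zeta$ is a positive rational number; for instance, $\xi=\zeta$. Then there is a finite, possibly empty, list of primitive morphic subshifts $Z_j\subset X_\zeta\times X_\xi$ such that every ergodic joining of $X_\zeta$ and $X_\xi$ is either of Kronecker type or the invariant measure of $({\rm id}\times T^i)Z_j$ for some $j$ and some $i\in\Z$. The joinings of the second kind are finite extensions of both systems.
\end{theorem}

A map between subshifts is {\em finitary} if each of its coordinates agrees almost everywhere with a function that is locally constant on an open set of full measure.

\begin{corollary}\label{cor-iso}
Under the same assumptions, every measure-theoretic factor map $X_\zeta\to X_\xi$ is finitary, and there are finitely many such maps up to powers of the shift. In particular, the powers of $T$ have finite index in the measure-theoretic centralizer of $(X_\zeta,T,\mu)$.
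\end{corollary}

\begin{corollary}\label{cor-any}
Let $\zeta$ be primitive, with $\theta_\zeta$ satisfying \eqref{H}.
\begin{enumerate}
\item[(i)] An ergodic joining of $X_\zeta$ with an arbitrary ergodic system $Y$ is of Kronecker type or is a finite extension of $Y$.
\item[(ii)] Every measure-theoretic factor of $X_\zeta$ has discrete spectrum or finite fibres.
\item[(iii)] If $X_\zeta$ is weakly mixing, then it is mildly mixing.
\end{enumerate}
\end{corollary}

\begin{remark}
(1) Corollary~\ref{cor-any}(i) is the counterpart of a theorem of Ratner on horocycle flows \cite{Ratner}.

(2) The proof locates the subshifts $Z_j$. Each comes from an exact overlap between the graphs of two self-affine functions attached to $\theta'$, of the kind used in \cite[Section 5]{BeSo}. These overlaps replace the bi-substitution and can be examined in examples. In Section~\ref{examples} we show that $0\to0111$, $1\to0$ has two-fold minimal self-joinings.

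(3) An interval exchange that is periodic under Rauzy induction is isomorphic to a primitive substitution system. Our results therefore apply to it, for any number of intervals, when its scaling factor satisfies \eqref{H}. In contrast, a typical exchange of three intervals has a very large set of ergodic self-joinings \cite{CE}.
\end{remark}

Section~\ref{outline} sketches the argument and fixes the notation. Section~\ref{evertse} contains the arithmetic input. Spectral measures are treated in Section~\ref{spectral}, and joinings in Section~\ref{overlaps}, where the theorem and its corollaries are proved. Section~\ref{examples} contains the example and some questions.

\section{Outline of the proof of Theorem~\ref{th-main}}\label{outline}

A pair $(x,y)\in X_\zeta\times X_\xi$ carries two hierarchies of blocks. At level $n$ the blocks have length of order $\theta^n$, and the two hierarchies are displaced by an amount $\theta^nu_n$. Passing down one level multiplies $u_n$ by $\theta$ and adds a digit from $\Q(\theta)$, up to a small error. Given an ergodic joining, we show that one of two things happens. Either $u_n$ stays close to a fixed finite set for all large $n$, and then the joining is morphic, or the distribution of $u_n$ is asymptotically non-atomic.

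In the second case, a nonzero correlation between $f(x)$ and $g(y)$ forces one long word of $y$ to correlate with many shifts of one long word of $x$. These shifts contain a deep binary tree with well separated scales. We prove that the averages of $f$ along such trees are small if $f$ has continuous spectral measure, so the joining is of Kronecker type.

Both steps rest on one lemma, which says that certain algebraic numbers have no sparse expansion in base $\theta$. It involves the two embeddings of $\Q(\theta)$ supplied by \eqref{H}, and their roles are exchanged between its two applications.

\subsection{Non-concentration of spectral measures}
Let $\T=\R/\Z$ and $e(t)=e^{2\pi it}$, and write $\|t\|$ for the distance from $t$ to $\Z$. Put $Uf=f\circ T$. The spectral measure $\sig_f$ is defined by $\langle U^jf,f\rangle=\int e(j\om)\,d\sig_f(\om)$. The estimate for trees comes from the following result.

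\begin{theorem}\label{th-spec}
Let $\zeta$ be primitive, with $\theta_\zeta$ satisfying \eqref{H}, and let $f\in L^2(X_\zeta,\mu)$ be orthogonal to all eigenfunctions. For every $\eps>0$ there is $\delta>0$ such that
\[
\sig_f\bigl(\Lambda+[-\delta\rho,\delta\rho]\bigr)\le\eps
\]
for every $\rho\in(0,\frac12]$ and every $\rho$-separated set $\Lambda\subset\T$.
\end{theorem}

\begin{remark}
Under \eqref{H}, Bufetov and Solomyak \cite{BuSo} obtained a logarithmic modulus of continuity for the spectral measures of the self-similar flow; see \cite{BMS} for $\Z$-actions. Such bounds concern one interval at a time. Theorem~\ref{th-spec} concerns up to $1/\rho$ intervals at once, with $\delta$ independent of $\rho$.
\end{remark}

\subsection{Standing notation}
Let $\B$ be the alphabet of $\xi$. Passing to powers of the substitutions does not change the subshifts, and it preserves \eqref{H} because $|\theta'|<\theta$. We may thus assume that $\theta_\zeta=\theta_\xi=\theta$ and that $|\xi(b)|\ge2$ for all $b$. Put $K=\Q(\theta)$, and let $z\mapsto z'$ be the embedding $K\to\C$ that sends $\theta$ to $\theta'$.

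For a word $\w$ over $\A$ let $\ell(\w)=\lim\theta^{-n}|\zeta^n(\w)|$. This length is positive and additive, and $\ell(\zeta(\w))=\theta\ell(\w)$. It takes values in $K$, since the Perron projection has entries in $K$. For words over $\B$ we define $\ell$ using $\xi$. There is $\eta\in(1/\theta,1)$ such that
\begin{equation}\label{len}
|\zeta^n(a)|=\theta^n\bigl(\ell(a)+O(\eta^n)\bigr),\qquad |\xi^n(b)|=\theta^n\bigl(\ell(b)+O(\eta^n)\bigr).
\end{equation}
Define $\gamma\in(0,\frac12)$ by $\theta^{2\gamma}\eta=1$. Then $\theta^i\eta^m\le\eta^{m/2}$ for $i\le\gamma m$.

As $\theta$ is irrational, the substitutions are aperiodic. By Moss\'e's theorem \cite{Mosse}, for every $n$ each $x\in X_\zeta$ has a unique representation $x=T^{r_n}\zeta^n(x^{(n)})$ with $x^{(n)}\in X_\zeta$ and $0\le r_n<|\zeta^n(a_n)|$, where $a_n=x^{(n)}_0$. The representation depends continuously on $x$. It cuts $x$ into {\em $n$-blocks} $\zeta^n(a)$, and we call $a$ the type of such a block. The cuts are nested as $n$ varies. The clopen sets $\{a_n=a,\ r_n=r\}$ are the {\em floors} of level $n$; they have measure $\theta^{-n}\mu([a])$. For almost every $x$, the $n$-blocks containing the origin exhaust $\Z$. Hence the functions {\em of finite level}, those constant on all floors of some level, are dense in $L^2$.

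\section{A result of Evertse and its consequence}\label{evertse}

Let $S$ be a finite set of prime ideals of $K$. For a nonzero algebraic integer $x\in K$, let $N_S(x)$ be the norm of the part of the ideal $(x)$ prime to $S$. The following consequence of the Subspace Theorem is \cite[Theorem 2]{Ev}, applied at a single archimedean place.

\begin{theorem}[Evertse]\label{th-ev}
Let $|\cdot|_1$ be the absolute value induced by an embedding $K\to\C$. For every $r$ and $\eps>0$ there is $c=c(K,S,r,\eps)>0$ with the following property. If $x_0,\dots,x_r\in K$ are algebraic integers, no nonempty subsum of which vanishes, and all their conjugates have modulus at most $H$, then
\[
|x_0+\dots+x_r|_1\ \ge\ c\,H^{-\eps}\,\max_j|x_j|_1\,\prod_{j}N_S(x_j)^{-1}.
\]
\end{theorem}

The next lemma adapts the treatment of lacunary series by Corvaja and Zannier \cite{CZ}.

\begin{lemma}\label{lem-digits}
Let $|\cdot|_1$ and $|\cdot|_2$ be the absolute values $z\mapsto|z|$ and $z\mapsto|z'|$, in either order. Let $\Dk\subset K$ be finite, and let $z_0\in K$ satisfy
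\begin{equation}\label{escape}
|z_0|_2>\frac{\max_{d\in\Dk}|d|_2}{|\theta|_2-1}.
\end{equation}
Given $A,B>0$, the following holds for all sufficiently large $D$. If $z_{i+1}=\theta z_i+d_i$ with $d_i\in\Dk$ for $0\le i<D$, and $|z_i|_1\le B$ for $i\le D$, then more than $A\log D$ of the digits $d_i$ are nonzero.
\end{lemma}

\begin{proof}
After clearing denominators, $z_0$ and the digits are algebraic integers. Let $S$ consist of the primes dividing $\theta$ or a nonzero element of $\Dk$. By induction, every $z_N$ satisfies \eqref{escape}. In particular $z_N\ne0$, so its norm has modulus at least one. Hence there is $C$, depending only on $\theta$, $\Dk$ and $z_0$, such that for $N\ge1$ we have $|z_N|_1\ge C^{-N}$, and the norm and all conjugates of $z_N$ have modulus at most $C^N$. We also take $C$ larger than the moduli of all conjugates of $\theta$ and of the digits. Fix an integer $J\ge2$ with $|\theta|_1^{J-1}>C^3$.

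Suppose that at most $A\log D$ digits are nonzero. For large $D$, at least $\log D/(3\log J)$ of the intervals $[J^j,J^{j+1})$ lie in $[\sqrt D,D]$. One of them, $[N,JN)$, contains at most $3A\log J$ indices of nonzero digits. Write
\[
z_{JN}=\theta^{(J-1)N}z_N+\sum_{N\le i<JN,\ d_i\ne0}\theta^{JN-1-i}d_i .
\]
By \eqref{escape} for $z_N$, the first term is larger in $|\cdot|_2$ than all the others together, so no subsum containing it vanishes. Delete a maximal vanishing subsum of the other terms, and apply Theorem~\ref{th-ev} to what remains, with $\eps=1/J$ and $H=C^{JN}$. The first term has $N_S\le C^N$, and the others have $N_S=1$. Therefore
\[
B\ge|z_{JN}|_1\ge c\,|\theta|_1^{(J-1)N}C^{-3N},
\]
with $c$ independent of $D$. Since $N\ge\sqrt D$, this is false for large $D$.
\end{proof}

\section{Spectral measures at all scales}\label{spectral}

Passing to a further power, we may assume that there is a word $\w$, starting with a letter $c$, such that $\w c$ occurs in every $\zeta(a)$. Put $h_m=|\zeta^m(\w)|$. Let $\sum_{j=0}^gb_jX^j$ be the minimal polynomial of $\theta$, and let $\eps_0=1/(4\sum|b_j|)$.

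\begin{lemma}\label{lem-res}
For every $A$ there is $R_0$ such that, if $R_0\le D\le m$ and $\theta^{-m}\le|\beta|<\theta^{1-m}$, then $\|\beta h_j\|\ge2\eps_0$ for more than $2A\log D$ indices $j\in[m,m+D)$.
\end{lemma}

\begin{proof}
Put $\beta_0=\beta\theta^m\ell(\w)$, so that $\ell(\w)\le|\beta_0|\le\theta\ell(\w)$. Let $k_i$ be an integer nearest to $\beta h_{m+i}$. By \eqref{len},
\begin{equation}\label{round}
|k_i-\beta_0\theta^i|\le\|\beta h_{m+i}\|+O(\eta^{m/2}),\qquad 0\le i\le\gamma D.
\end{equation}
Write $\sum b_jX^j=(X-\theta)Q(X)$ with $Q=\sum c_jX^j\in K[X]$, and set
\[
z_i=\sum_jc_jk_{i+j},\qquad d_i=z_{i+1}-\theta z_i=\sum_jb_jk_{i+j},\qquad 0\le i\le\gamma D-g.
\]
By \eqref{round}, the $d_i$ are bounded integers. For large $m$, we have $d_i=0$ unless $\|\beta h_{m+i+j}\|\ge2\eps_0$ for some $0\le j\le g$.

The polynomial $\sum c_j'X^j$ vanishes at $\theta$, while $Q(\theta)\ne0$. Hence
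\[
z_i'=O(1),\qquad z_i=\beta_0Q(\theta)\theta^i+O(1).
\]
For a fixed large $i_0$, the number $z_{i_0}$ lies in a fixed finite set and satisfies \eqref{escape} with $|z|_2=|z|$. Apply Lemma~\ref{lem-digits} from the index $i_0$ on, with $4(g+1)A$ in place of $A$. For large $D$ it gives more than $2(g+1)A\log D$ nonzero digits, and the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th-spec}]
For each set $E$, the quantity $\sig_f(E)^{1/2}$ is a $1$-Lipschitz function of $f$. So it suffices to prove the estimate for the continuous part $\sig$ of $\sig_f$, where $f$ is any function of some level $n_0$ with $|f|\le1$. We use the large sieve inequality \cite{Mont}: for a $\rho$-separated set $\Lambda$,
\begin{equation}\label{sieve}
\sum_{\om\in\Lambda}\Bigl|\sum_{0\le j<H}c_je(-j\om)\Bigr|^2\le(H+\rho^{-1})\sum_j|c_j|^2 .
\end{equation}

For $m\ge n_0$ let $F_{m,a}(r)$ be the value of $f$ on the floor $\{a_m=a,\ r_m=r\}$, and put
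\[
\Mk_m(\om)=\max_a\frac1{\theta^m\ell(a)}\Bigl|\sum_rF_{m,a}(r)e(-r\om)\Bigr|.
\]
As in \cite{BuSo}, split the sum over an $(m+1)$-block into sums over $m$-blocks. Two of these blocks have type $c$ and are at distance $h_m$. Since $|1+e(t)|\le2-\|t\|^2$, we obtain
\begin{equation}\label{contr}
\Mk_{m+1}(\om)\le\bigl(1-c_1\|\om h_m\|^2\bigr)\Mk_m(\om)
\end{equation}
with a constant $c_1\in(0,1)$. Choose $A$ with $A\log(1-c_1\eps_0^2)\le-1$, and take a large integer $R\ge\max(R_0,n_0)$.

Given $\rho$ and $\Lambda$, let $n\ge2R$ be minimal with $\theta^{R-n}\le\rho$. Then $\theta^n\le\theta^{2R}/\rho$. For $R\le m\le n-R$ put $D(m)=\min(m,n-m)$. Call $m$ {\em rich} for $\om$ if $\|\om h_j\|\ge\eps_0$ for more than $A\log D(m)$ indices $j\in[m,m+D(m))$. In that case \eqref{contr} gives $\Mk_n(\om)\le\Mk_m(\om)/D(m)$. Let $\Lambda_m$ consist of those $\om\in\Lambda$ whose largest rich level is $m$, and let $\Lambda_*$ consist of those with no rich level.

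Take distinct $\om,\wt\om\in\Lambda$, and define $j$ by $\theta^{-j}\le\|\om-\wt\om\|<\theta^{1-j}$. Then $j\le n-R$. If $j\ge R$, Lemma~\ref{lem-res} applied to the difference shows that $j$ is rich for $\om$ or for $\wt\om$. Consequently $\Lambda_m$ is $\theta^{-m}$-separated, and $\#\Lambda_*\le\theta^R$. By \eqref{sieve}, $\sum_{\Lambda_m}\Mk_m^2=O(1)$, so
\[
\sum_{\om\in\Lambda\setminus\Lambda_*}\Mk_n(\om)^2\le C\sum_mD(m)^{-2}=O(1/R).
\]

Let $N=\lfloor1/(2\delta\rho)\rfloor$ and $S(x,\om)=N^{-1}\sum_{j<N}f(T^jx)e(-j\om)$. By the spectral theorem,
\[
\sig_f([\om-\delta\rho,\om+\delta\rho])\le\frac{\pi^2}4\int|S(x,\om)|^2\,d\mu(x).
\]
The interval $[0,N)$ consists of $O(N\theta^{-n})$ complete $n$-blocks of $x$ and at most two partial ones. In the norm of $\ell^2(\Lambda\setminus\Lambda_*)$, the sum over a complete block is $O(\theta^nR^{-1/2})$. By \eqref{sieve}, the sum over a partial block is $O(\theta^n)$. As $\theta^n/N=O(\delta\theta^{2R})$, we conclude that
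\[
\sig\bigl(\Lambda+[-\delta\rho,\delta\rho]\bigr)\le C\bigl(R^{-1}+\delta^2\theta^{4R}\bigr)+\theta^R\sup_\om\sig([\om-\delta,\om+\delta]).
\]
Choose first $R$ and then $\delta$, using the continuity of $\sig$.
\end{proof}

\begin{defi}
Let $0<\delta<\frac12$. A {\em $\delta$-tree of depth $0$} is a single real number. A {\em $\delta$-tree of depth $j+1$} is a disjoint union $\Gamma=\Gamma_0\cup\Gamma_1$ of two $\delta$-trees of depth $j$, with $\diam\Gamma_i\le\delta\diam\Gamma$ for $i=0,1$.
\end{defi}

\begin{corollary}\label{cor-tree}
Let $f$ be orthogonal to all eigenfunctions, and let $\eps>0$. There are $\delta$ and $j$ such that $\bigl\|2^{-j}\sum_{t\in\Gamma}U^tf\bigr\|_2\le\eps$ for every $\delta$-tree $\Gamma\subset\Z$ of depth $j$.
\end{corollary}

\begin{proof}
Assume $\|f\|_2=1$. Let $P_\Gamma(\om)$ be the average of $e(t\om)$ over $t\in\Gamma$; norms of these polynomials are taken in $L^2(\sig_f)$. Let $\Gamma=\Gamma_0\cup\Gamma_1$, with $\|P_{\Gamma_0}\|\le\|P_{\Gamma_1}\|$, and suppose that $\|P_{\Gamma_1}\|\ge\eps$. Then $G=\{|P_{\Gamma_1}|\ge\eps/2\}$ has measure at least $3\eps^2/4$. Let $E$ be the part of $G$ where $|P_{\Gamma_0}-P_{\Gamma_1}|\le\delta$.

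Choose $t_i\in\Gamma_i$ with $|t_1-t_0|=t:=\diam\Gamma$, and put $\rho=1/(2t)$. The functions $e(-t_i\om)P_{\Gamma_i}(\om)$ vary by at most $\pi\delta$ over distance $\rho$. So if $\om,\wt\om\in E$ and $\|\om-\wt\om\|\le\rho$, then
\[
\tfrac\eps2\,|e(t\om)-e(t\wt\om)|\le(2+2\pi)\delta,
\]
which gives $\|\om-\wt\om\|\le9\delta\rho/\eps$. Apply Theorem~\ref{th-spec} to a maximal $\rho$-separated subset of $E$. It yields $\sig_f(E)\le\eps^2/4$ if $\delta$ is small in terms of $f$ and $\eps$. Thus $\|P_{\Gamma_0}-P_{\Gamma_1}\|^2\ge\delta^2\eps^2/2$, and the parallelogram law gives
\[
\|P_\Gamma\|^2\le\|P_{\Gamma_1}\|^2-\delta^2\eps^2/8 .
\]
By induction, $\|P_\Gamma\|^2\le\max(\eps^2,\,1-j\delta^2\eps^2/8)$ at depth $j$.
\end{proof}

\section{Overlaps of two hierarchies}\label{overlaps}

Following overlaps of tiles under a substitution is a classical device in the study of discrete spectrum \cite{Sol97}. There the set of overlaps is finite. Here it is not, and our task is to isolate a finite part of it and to control the rest. Throughout this section, levels are assumed to exceed a threshold depending only on $\zeta$ and $\xi$.

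\subsection{States and flat triples}
Let $\lmin$ and $L-1$ be the least and the greatest value of $\ell$ on $\A\cup\B$. Fix a real number $\chi\notin K$ with $0<\chi<\min(1,\lmin)$; its purpose is to prevent ties. Fix also an integer $M\ge3\theta L/\lmin$.

Let $(x,y)\in X_\zeta\times X_\xi$. The $n$-block of $x$ containing the origin has type $a_n$ and starts at $-r_n$. Let $s_n$ be the last starting point of an $n$-block of $y$ with $s_n\le-r_n-\chi\theta^n$. Let $v_n\in\B^M$ list the types of the $M$ consecutive $n$-blocks of $y$ from $s_n$ on. Put
\[
t_n=-r_n-s_n,\qquad u_n=\theta^{-n}t_n\in[\chi,L].
\]
We call $(a_n,v_n,t_n)$ the {\em state} at level $n$. It determines both $x$ and $y$ along the $n$-block of $x$.

Let the words $p_n$ and $q_n$ list the types of the $(n-1)$-blocks in $x[-r_n,-r_{n-1})$ and in $y[s_n,s_{n-1})$ respectively. Then $p_na_{n-1}$ is a prefix of $\zeta(a_n)$. Since $\ell(q_n)<3\theta L$, we have $|q_n|<M$, so $q_nv_{n-1}$ is a prefix of $\xi(v_n)$. The state at level $n$ and the prefix $p_n$ thus determine the state at level $n-1$. By \eqref{len},
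\begin{equation}\label{rec}
u_{n-1}=\theta u_n+d_n+O(\eta^n),\qquad d_n=\ell(p_n)-\ell(q_n),
\end{equation}
where $d_n$ ranges over a finite set $\Dk_0\subset K$.

We next recall the self-affine functions of Dumont and Thomas \cite{DT}. They are pieces of the cocycle $\Phi^+$ of \cite[Section 5]{BeSo} for the eigenvector $(\ell(a)')_a$. Let $a$ be a word over $\A$. The points $\theta^{-j}\ell(p)$, where $p$ is a prefix of $\zeta^j(a)$, cut $[0,\ell(a)]$ into {\em intervals of generation $j$}, each having a type. A cut point of a later generation in such an interval differs from its left end by a sum $\sum_{i>j}\theta^{-i}e_i$, with $e_i$ in a fixed finite subset of $K$. The conjugate of this sum is $O(|\theta'|^{-j})$. So $t\mapsto t'$ is uniformly continuous on the set of all cut points, and it extends to a continuous function $\phi_a:[0,\ell(a)]\to\C$. Define $\phi_v$ in the same way for words $v$ over $\B$.

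\begin{defi}
A {\em triple} is an element $(a,v,w)$ of $\A\times\B^M\times[\chi,L]$. It is {\em flat} if the function $\Delta(t)=\phi_a(t)-\phi_v(w+t)$ is constant on $[0,\ell(a)]$.

Each prefix $pa^*$ of $\zeta(a)$, with $a^*$ a letter, gives a {\em child} $(a^*,v^*,w^*)$ of the triple. Here $q$ is the longest prefix of $\xi(v)$ with $\ell(q)\le\theta w+\ell(p)-\chi$, the word $v^*$ consists of the next $M$ letters, and $w^*=\theta w+\ell(p)-\ell(q)$.
\end{defi}

\begin{lemma}\label{lem-flat}
There are finitely many flat triples. Their children are flat, and the set $W$ of their third coordinates lies in $K$.
\end{lemma}

\begin{proof}
If $(a,v,w)$ and $(a,v,w+h)$ are flat, then $\phi_a(t+h)-\phi_a(t)$ does not depend on $t$. Infinitely many flat triples would give this for some $a$ and arbitrarily small $h>0$, so $\phi_a$ would be linear. But $|\phi_a(t)/t|$ is of order $(\theta/|\theta'|)^j\to\infty$ at the first positive cut point of generation $j$. This proves finiteness.

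Children are flat because $\phi_{a^*}(t)=\theta'\phi_a(\theta^{-1}(\ell(p)+t))-\ell(p)'$, and similarly for $\phi_{v^*}$. Hence $\theta W\subset W+K$. As $W$ is finite, each $w\in W$ satisfies $(\theta^i-\theta^j)w\in K$ for some $i\ne j$.
\end{proof}

Choose $\eps_1>0$ so small that distinct points of $W$ are more than $3\theta\eps_1$ apart, and that $|\theta w+\ell(p)-\chi-\ell(q)|>2\theta\eps_1$ for all $w\in W$, all prefixes $p$ of the words $\zeta(a)$, and all words $q$ of length at most $M$. This is possible because $\chi\notin K$.

Call level $n$ {\em locked} at $(x,y)$ if there is a flat triple $\kappa_n=(a_n,v_n,w_n)$ with $|u_n-w_n|<\eps_1$. Otherwise call it {\em free}, and set $w_n=0$. The choice of $\eps_1$ and \eqref{rec} give the following:
\begin{equation}\label{lock}
\begin{gathered}
\text{if $n$ and $n-1$ are locked, then $\kappa_{n-1}$ is the child of $\kappa_n$ given by $p_n$,}\\
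\text{and } w_{n-1}=\theta w_n+d_n.
\end{gathered}
\end{equation}

Let $\lam$ be a joining. The {\em $n$-segment} of $(x,y)$ is the finite set of points $(T^ix,T^iy)$ with $i$ in the $n$-block of $x$ containing the origin. Let $\Gk_n$ be the $\sigma$-algebra of measurable unions of $n$-segments. These $\sigma$-algebras decrease, the state at level $n$ is $\Gk_n$-measurable, and the conditional measures of $\lam$ on segments are uniform. For each $j$ there is $\alpha_j\in(0,1)$ such that every $n$-segment occupies at least the proportion $\alpha_j$ of its $(n+j)$-segment.

Almost every point lies in the same $n$-segment as its image, for all large $n$. Hence, if $\lam$ is ergodic, the reverse martingale theorem gives
\begin{equation}\label{mart}
\E[\psi\mid\Gk_n]\to\int\psi\,d\lam\quad\text{in }L^1,\qquad\text{for all }\psi\in L^1(\lam).
\end{equation}
For the same reason, an ergodic joining is of one of two kinds. Either almost every point has infinitely many free levels, and we call $\lam$ {\em free}, or almost every point has finitely many, and we call $\lam$ {\em locked}.

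\subsection{Free joinings}
Put $W_0=W\cup\{0\}$. Let $\Dk$ be the difference set of $\theta W_0+\Dk_0-W_0$; it contains $\Dk_0-\Dk_0$. Let
\[
C_0=\frac{\max_{d\in\Dk}|d'|}{|\theta'|-1},\qquad C_1=C_0+2\max_{w\in W_0}|w'|.
\]
For an integer $k$, chosen in the next lemma, put $z_m=\sum_{i=1}^k\theta^{i-1}d_{m+i}$. This function is constant on $m$-segments, and
\begin{equation}\label{reck}
u_m=\theta^ku_{m+k}+z_m+O_k(\eta^m).
\end{equation}

\begin{lemma}\label{lem-branch}
There is $k$ such that every $(m+k)$-segment on which level $m+k$ is free contains two $m$-segments on which the values of $z_m'$ differ by more than $C_1$.
\end{lemma}

\begin{proof}
Write $(a,v,u)=(a_{m+k},v_{m+k},u_{m+k})$. By compactness, the oscillation of the function $\Delta$ of this triple is bounded below by a positive constant. The $m$-segments correspond to the proper prefixes $p$ of $\zeta^k(a)$, and $z_m=\ell(p)-\ell(q)$ for a prefix $q$ of $\xi^k(v)$. By \eqref{reck}, $\theta^{-k}\ell(q)=u+\theta^{-k}\ell(p)+O(\theta^{-k})$ when $m$ is large in terms of $k$. So, uniformly as $k\to\infty$,
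\[
(\theta')^{-k}z_m'=\phi_a(\theta^{-k}\ell(p))-\phi_v(\theta^{-k}\ell(q))=\Delta(\theta^{-k}\ell(p))+o(1).
\]
The points $\theta^{-k}\ell(p)$ become dense in $[0,\ell(a)]$, and $|\theta'|^k\to\infty$.
\end{proof}

Fix this $k$, and let $\alpha=\alpha_k$. Call a set $E$ {\em narrow at $m$} if, at any two points of $E$ in a common $(m+k)$-segment, the values of $z_m'$ differ by at most $C_1$.

\begin{lemma}\label{lem-prune}
Let a measurable set $E$ be narrow at every $m$ in a finite set $\mathcal J$. Suppose that, at each point of $E$, level $m+k$ is free for at least $N$ values $m\in\mathcal J$. Then $\lam(E)\le k(1-\alpha)^{N/k}$.
\end{lemma}

\begin{proof}
Let $E_m$ be the union of the $m$-segments that meet $E$, and let $\iota_m$ be the indicator of the event that level $m+k$ is free. By Lemma~\ref{lem-branch}, the $\Gk_m$-measurable function $Y_m=\mathbf 1_{E_m}(1-\alpha)^{-\iota_m}$ satisfies $\E[Y_m\mid\Gk_{m+k}]\le1$. So the product of the $Y_m$ over each residue class of $\mathcal J$ modulo $k$ has integral at most one. At each point of $E$, one of these $k$ products is at least $(1-\alpha)^{-N/k}$.
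\end{proof}

\begin{prop}\label{prop-diffuse}
For every $\eps>0$ there are $\delta>0$ and $n_1$ such that $\lam\{u_n\in I\}\le\eps$ for all free joinings $\lam$, all $n\ge n_1$, and all intervals $I$ of length $\delta$.
\end{prop}

\begin{proof}
Choose $N$ with $k(1-\alpha)^{N/k}\le\eps/2$, and $A$ with $(1-\alpha)^{A/k}\le e^{-2}$. Let $\nu(D)$ be the number of $m\in[n,n+D)$ for which level $m+k$ is free. Take a large $R$ with $A\log R\ge N$.

\smallskip
{\em Step 1: $\lam\{\nu(R)<N\}\le\eps/2$ if $R$ is large enough.} Partition this event into sets $E^D$, where $D\in(R,\infty]$ is the first integer after $R$ with $\nu(D)>A\log D$. We claim that $E^D$ is narrow at each $m\in[n+R,n+D)$.

Take two points of $E^D$ in one $(m+k)$-segment, and mark the data of the second with a tilde. Each has at most $A\log(m-n)+k$ free levels in $[n,m]$. Put $c_j=\theta w_j+d_j-w_{j-1}$, and define
\[
\mathsf z_0=z_m-\wt z_m-w_m+\wt w_m,\qquad \mathsf z_{i+1}=\theta\mathsf z_i+(c_{m-i}-\wt c_{m-i}).
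\]
The digits of this recursion lie in $\Dk$. By \eqref{lock}, at most $4(A\log(m-n)+k)$ of the first $m-n$ digits are nonzero. By \eqref{rec} and \eqref{reck}, and because $\theta\eta>1$,
\[
\mathsf z_i=(u_{m-i}-w_{m-i})-(\wt u_{m-i}-\wt w_{m-i})+O(\theta^i\eta^m).
\]
So $\mathsf z_i$ is bounded for $i\le\gamma(m-n)$. The number $\mathsf z_0$ lies in a fixed finite set. If $R$ is large, Lemma~\ref{lem-digits} with $|z|_2=|z'|$ forces $|\mathsf z_0'|\le C_0$. Hence $|z_m'-\wt z_m'|\le C_1$, as claimed.

For finite $D$, Lemma~\ref{lem-prune} now gives
\[
\lam(E^D)\le k(1-\alpha)^{(A\log D-N)/k}\le k(1-\alpha)^{-N/k}D^{-2}.
\]
It also gives $\lam(E^\infty)=0$, since $\nu(D)\to\infty$ almost everywhere. Summing over $D>R$ completes the step.

\smallskip
{\em Step 2.} Fix $R$, and let $E=\{\nu(R)\ge N,\ u_n\in I\}$. Let $m\in[n,n+R)$, and take two points in one $(m+k)$-segment with $|z_m'-\wt z_m'|>C_1$. Then
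\[
u_n-\wt u_n=\theta^{m-n}(z_m-\wt z_m)+\sum_{j=n+1}^m\theta^{j-n-1}(d_j-\wt d_j)+O_R(\eta^n).
\]
Apart from the error term, the right side lies in a finite subset of $K$ depending only on $R$. It is nonzero, because its conjugate is nonzero by the definition of $C_0$. So, for small $\delta$ and large $n$, the two points cannot both lie in $E$. Thus $E$ is narrow at all these $m$, and $\lam(E)\le\eps/2$ by Lemma~\ref{lem-prune}.
\end{proof}

\begin{prop}\label{prop-kron}
A free joining is of Kronecker type.
\end{prop}

\begin{proof}
Otherwise there are real $f\in L^2(X_\zeta)$ and $g\in L^2(X_\xi)$, with $f$ orthogonal to all eigenfunctions, such that $\int f(x)g(y)\,d\lam=1$. Let $\eps>0$ be small, and take $\delta$ and $j$ from Corollary~\ref{cor-tree}. Choose real functions $f_1,g_1$ of finite level within $\eps$ of $f,g$ in $L^2$. Then $\int f_1(x)g_1(y)\,d\lam>3/4$.

For large $n$, let $F_{n,a}$ be the sequence of values of $f_1$ along an $n$-block of type $a$. Let $G_{n,v}$ be the sequence of values of $g_1$ along consecutive $n$-blocks of types $v$. In the state $(a,v,t)$, the conditional expectation of $f_1(x)g_1(y)$ given $\Gk_n$ equals
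\[
c_n(a,v,t)=\frac1H\sum_{0\le r<H}F_{n,a}(r)\,G_{n,v}(t+r),\qquad H=|\zeta^n(a)|.
\]
Put $B_n=\{t:\ c_n(a,v,t)\ge1/2\}$. By \eqref{mart}, for some fixed $(a,v)$ and along a subsequence, the events $\{a_n=a,\ v_n=v,\ t_n\in B_n\}$ have measure bounded away from zero. Restrict $\lam$ to these events and consider the distributions of $u_n$. Along a further subsequence they converge to a nonzero measure, which is non-atomic by Proposition~\ref{prop-diffuse}.

The support of the limit is a perfect set, so it contains $(\delta/2)$-trees of depth $j$ and arbitrarily small diameter. Each point of the support is a limit of points of $\theta^{-n}B_n$. Hence, along a subsequence, $B_n$ contains a $\delta$-tree $\Gamma$ of depth $j$ with $\diam\Gamma=o(\theta^n)$.

Put $t_0=\min\Gamma$ and $\bar f=2^{-j}\sum_{t\in\Gamma}U^{t_0-t}f_1$. The set $t_0-\Gamma$ is also a $\delta$-tree, so $\|\bar f\|_2\le2\eps$. For $\diam\Gamma\le r<H$, the function $\bar f$ has a constant value $\bar F(r)$ on the floor $\{a_n=a,\ r_n=r\}$. Average the inequalities $c_n(a,v,t)\ge1/2$ over $t\in\Gamma$, after shifting the summation index by $t-t_0$. This gives
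\[
\frac12\le\frac1H\sum_{\diam\Gamma\le r<H}\bar F(r)\,G_{n,v}(t_0+r)+o(1).
\]
All floors of level $n$ have measure comparable to $1/H$, and $G_{n,v}$ passes through each floor at most $M$ times. By the Cauchy--Schwarz inequality the right side is at most $C\|\bar f\|_2\|g_1\|_2+o(1)$, where $C$ depends only on $\zeta$ and $\xi$. For small $\eps$ this is a contradiction.
\end{proof}

\subsection{Locked joinings and conclusion of the proof}

\begin{prop}\label{prop-locked}
Each locked joining $\lam$ is the invariant measure of a primitive morphic subshift, and it is a finite extension of $X_\zeta$. There is $c>0$ such that, at all large levels, every state of positive measure has measure at least $c$. There are finitely many locked joinings up to the maps ${\rm id}\times T^i$.
\end{prop}

\begin{proof}
{\em Step 1: the triples.} Make the flat triples into a finite directed graph, with an edge from a triple to each of its children. By \eqref{lock}, almost surely $\kappa_n$ lies in a single strongly connected component $\Rk$ for all large $n$. By ergodicity, $\Rk$ does not depend on the point.

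No edge leaves $\Rk$. Otherwise, for some $j$, every vertex of $\Rk$ would begin a path of length $j$ that leaves $\Rk$. Given $\Gk_n$, the prefixes $p_n,\dots,p_{n-j+1}$ follow this path with probability at least $\alpha_j$. The probability of being locked with $\kappa_n\in\Rk$ at all levels of a long interval would then be exponentially small, which is a contradiction.

Let $e$ be the period of $\Rk$. By ergodicity again, there is a non-random $e$-periodic sequence $\Rk_n$ of cyclic classes such that, almost surely, $\kappa_n\in\Rk_n$ for large $n$. For a suitable $j$, every vertex of $\Rk_{n+j}$ is joined to every vertex of $\Rk_n$ by a path of length $j$. Hence
\begin{equation}\label{heavy}
\lam\{\kappa_n=\kappa\}\ge\alpha_j-o(1)\qquad\text{for all }\kappa\in\Rk_n.
\end{equation}

\smallskip
{\em Step 2: the offsets.} For a flat triple $\kappa=(a,v,w)$, an integer $0\le t\le L\theta^n$ and $0\le r<|\zeta^n(a)|$, put
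\[
\Theta_n(\kappa,t,r)=\theta^nw+\ell\bigl(\zeta^n(a)[0,r)\bigr)-\ell\bigl(\xi^n(v)[0,t+r)\bigr).
\]
At a locked level,
\[
\tau_n:=\Theta_n(\kappa_n,t_n,r_n)=\theta^nw_n+\ell(x[-r_n,0))-\ell(y[s_n,0)).
\]
By \eqref{lock}, $\tau_n$ is almost surely equal to a limit $\tau$ for all large $n$.

Define the {\em centre} of a real random variable $V$ as the unique $b$ with $\E\arctan(V-b)=0$. Let $b_n(\kappa,t)$ be the centre of $\Theta_n(\kappa,t,r)$ for uniformly distributed $r$, and let $b_\lam$ be the centre of $\tau$. Applying \eqref{mart} to the functions $\arctan(\tau-b)$, we see that $b_n(\kappa_n,t_n)\to b_\lam$ in probability. Increasing $t$ by one decreases $\Theta_n$ by at least $\lmin$, so
\begin{equation}\label{centre}
|b_n(\kappa,t)-b_n(\kappa,\wt t\,)|\ge\lmin|t-\wt t\,|.
\end{equation}
Thus for each $\kappa$ at most one $t$ satisfies $|b_n(\kappa,t)-b_\lam|<\lmin/2$. By \eqref{heavy}, such a value $t=t_n(\kappa)$ exists for $\kappa\in\Rk_n$ and large $n$, and the corresponding state is locked with triple $\kappa$.

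Call these states {\em regular}. The state at level $n$ is regular with probability tending to one, and each regular state has measure at least $c=\alpha_j/2$. A state at level $n-1$ obtained from a regular state has measure at least $\alpha_1c$. It must therefore be regular, once $n$ exceeds some $n_2$. Descending from arbitrarily high levels, we find that almost surely the states at all levels $n\ge n_2$ are regular.

\smallskip
{\em Step 3: the subshift.} For $\kappa\in\Rk_n$, let $\Psi_n(\kappa)$ be the word over $\A\times\B$ read along an $n$-segment in the corresponding regular state. For $n>n_2$ it is the concatenation of the words $\Psi_{n-1}(\kappa^*)$ over the children $\kappa^*$ of $\kappa$. Passing to children $e$ times defines a primitive substitution $\varsigma$ on $\Rk_{n_2}$, and $\Psi_{n_2+ie}=\Psi_{n_2}\circ\varsigma^i$. So $\lam$ is carried by the primitive morphic subshift $Z$ generated by these words.

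If the blocks of $x$ containing the origin exhaust $\Z$, then at most $\#\Rk$ points $y$ make all the states at levels $n\ge n_2$ regular. Hence $\lam$ is a finite extension of $X_\zeta$.

Finally, there are finitely many possibilities for the periodic sequence $(\Rk_n)$. Suppose that $\lam$ and $\wt\lam$ have the same one, and fix $\kappa\in\Rk$. By \eqref{centre}, the differences $t_n(\kappa)-\wt t_n(\kappa)$ are bounded, so they are constant along a subsequence. Then $\wt Z$ and some $({\rm id}\times T^i)Z$ share arbitrarily long words. Being minimal, they coincide.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th-main}]
By Proposition~\ref{prop-kron}, an ergodic joining that is not of Kronecker type is locked. Apply Proposition~\ref{prop-locked}. Exchanging $\zeta$ and $\xi$ shows that such a joining is also a finite extension of $X_\xi$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-iso}]
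We first show that $X_\xi$ does not have discrete spectrum. If it did, it would be isomorphic to a rotation of an infinite compact group. Every weak neighbourhood of the diagonal self-joining would then contain uncountably many ergodic self-joinings, and only countably many of them are locked. The events $\{u_n\in I\}$ are clopen, so the diagonal would satisfy the bound of Proposition~\ref{prop-diffuse}, applied to the pair $\xi,\xi$. But on the diagonal, $t_n$ is the length of the preceding $n$-block, and so takes at most $\#\B$ values. This is a contradiction.

Hence the graph of a factor map $\pi$ is not of Kronecker type, and the finiteness statements follow from Theorem~\ref{th-main}. Now take a floor of $X_\zeta$ of large level. By Proposition~\ref{prop-locked}, each letter taken by $\pi(x)_0$ with positive probability on this floor has conditional probability at least $c$. The floors generate the $\sigma$-algebra. By martingale convergence, the total measure of the floors on which two letters occur therefore tends to zero. So $\pi$ is finitary.
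\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-any}]
(i) Let $\lam_y$ be the conditional measures of the joining over $(Y,\nu)$. By ergodicity, either almost all of them have finite support or almost all are non-atomic. In the latter case consider the self-joining $\hat\lam=\int\lam_y\times\lam_y\,d\nu$. By Theorem~\ref{th-main}, all the ergodic self-joinings not of Kronecker type are carried by one Borel set with countable sections. This set is $\hat\lam$-null, so almost every ergodic component of $\hat\lam$ is of Kronecker type. If $f$ is orthogonal to the eigenfunctions, it follows that
\[
\int\Bigl|\int f\,d\lam_y\Bigr|^2d\nu=\int f\otimes\bar f\,d\hat\lam=0.
\]

(ii) Apply (i) to the graph of the factor map.

(iii) Suppose that $f$ has mean zero and $U^{n_i}f\to f$ with $n_i\to\infty$. Then, for every $\delta$, the measure $\sig_f$ is asymptotically carried by the $\delta/n_i$-neighbourhood of $n_i^{-1}\Z$. Theorem~\ref{th-spec} gives $f=0$.
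\end{proof}

\section{Examples and concluding remarks}\label{examples}

A system has {\em two-fold minimal self-joinings} if its ergodic self-joinings are the product measure and the graphs of the powers of $T$. An aperiodic system with this property has no proper nontrivial factors and commutes only with its powers. We verify the property for a standard non-Pisot substitution, whose diffraction was analysed in \cite{BFGR}.

\begin{example}
The substitution $\zeta:\ 0\to0111,\ 1\to0$ has two-fold minimal self-joinings.
\end{example}

Here $\theta=(1+\sqrt{13})/2$ and $\theta'=-s$, where $s=\theta-1>1$. We use $\zeta^2$ in Section~\ref{overlaps}; the functions $\phi_a$ are the same as for $\zeta$.

The system is weakly mixing. Indeed, let $h_n=|\zeta^n(0)|$, so that $h_0=1$, $h_1=4$ and $h_{n+1}=h_n+3h_{n-1}$. Since $00$ occurs in $X_\zeta$, an eigenvalue $e(\om)$ satisfies $\|\om h_n\|\to0$ by Host's criterion \cite{Host}. Both roots of the recurrence lie outside the unit circle, so $\om h_n\in\Z$ for large $n$. Consecutive terms $h_n$ are coprime, so $\om\in\Z$.

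It remains to find the locked joinings. Divide the real functions $\phi_a$ by $\ell(1)'$, so that their total increments are $-s$ for $a=0$ and $1$ for $a=1$. Put $P_a=\max\phi_a$ and $N_a=-\min\phi_a$. The relation $\phi_a(t)=-s^{-1}\phi_{\zeta(a)}(\theta t)$ gives
\begin{gather*}
sP_0=\max(N_0,\ s+N_1),\qquad sN_0=\max(P_0,\ 2-s+P_1),\\
sP_1=N_0,\qquad sN_1=P_0.
\end{gather*}
This system is contracting, and its unique solution is $P_1=1/(s^2-1)$, $N_0=N_1=sP_1$, $P_0=s^2P_1$. In particular $s+N_1>N_0$ and $P_0>2-s+P_1$.

Tracing where the extrema are attained, we see that $\phi_0$ has a unique maximum point, $t^*=\ell(0)\theta/(\theta^2-1)$, and it is interior. Moreover, the maximum point of either $\phi_a$ lies, in every positive even generation, in an interval of type $0$, at the same relative position as $t^*$ in $[0,\ell(0)]$.

Let $\lam$ be locked. Its component $\Rk$ is closed under taking children, so it contains a triple $(0,v,w)$. By flatness, $w+t^*$ is a local maximum of $\phi_v$. So, for large even $j$, it is the maximum point of $\phi_v$ on an interval of generation $j$. Consequently $t^*$ and $w+t^*$ occupy the same relative position in intervals of generation $j+2$ and type $0$.

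This means that $\Rk$ contains a triple $\kappa=(0,v^*,\ell(q))$, where $q0$ is a prefix of $v^*$. For this triple, $\Theta_n(\kappa,t,r)=0$ for all $r$ when $t$ is the length of the $n$-th image of $q$. By \eqref{centre}, $t_n(\kappa)$ stays within bounded distance of that length. So the subshift $Z$ shares arbitrarily long words with the graph of some $T^i$, and $\lam$ is the graph joining of $T^i$.

\medskip
Some hypothesis on $\theta$ is needed in Corollary~\ref{cor-iso}: the Fibonacci substitution is isomorphic to a rotation, and its centralizer is uncountable. Our results also leave aside the question in \cite{BeSo} of when the continuous spectrum is singular.

\subsection{Open Questions}
\begin{enumerate}
\item[(i)] Suppose that \eqref{H} holds, the characteristic polynomial of $\zeta$ is irreducible, and the system is weakly mixing. Does it have two-fold minimal self-joinings?
\item[(ii)] What are the self-joinings when $\theta$ is a Salem number, or when $\theta$ is a Pisot number and the system is nevertheless weakly mixing? Lemma~\ref{lem-digits} is not available in these cases.
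\item[(iii)] Can $\delta$ in Theorem~\ref{th-spec} be bounded effectively? Our proof inherits the ineffectivity of the Subspace Theorem.
\end{enumerate}

\end{document}
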